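\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\tk}{\widetilde\kappa}

\title{The character table of $SL_n$ over an arbitrary finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a closed formula for all values of all irreducible complex characters of $SL_n(k)$, for every $n$ and every finite field $k$. These characters were determined by Bonnaf\'e when $k$ is large enough, and by Shoji when its characteristic is not too small.

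\noindent We show that the character of a representation of $GL_n(k)$, twisted by a self-twist of order $d$, is an ordinary character of $GL_{n/d}(k)$ multiplied by Gauss sums and a power of $|k|$. The proof carries the character identity of $p$-adic automorphic induction through the head of parahoric restriction.
\end{abstract}

\section*{Introduction}
The purpose of this paper is to compute the character table of $SL_n(k)$, with no restriction on $n$ or on the finite field $k=\mathbb F_q$.

The characters of $GL_n(k)$ were found by Green \cite{Green}. Clifford theory deduces from them the number and the degrees of the characters of $SL_n(k)$ \cite{Leh,KG}, but not all their values. An irreducible representation $\Pi$ of $GL_n(k)$ splits on $SL_n(k)$ when it is isomorphic to its twist by a non-trivial character $\kappa$ of $k^\times$. To tell the constituents apart one needs the \emph{twisted character} $g\mapsto\tr(A\Pi(g))$, where the operator $A$ realizes this isomorphism.

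\medskip
The table is classical in small rank, see for instance \cite{SF}. Digne, Lehrer and Michel \cite{DLM} expressed the values at regular unipotent elements by Gauss sums. The most complete results come from character sheaves. Bonnaf\'e \cite{Bon} proved Lusztig's conjecture relating characters and character sheaves for special linear and special unitary groups, when $q$ is large enough. Shoji \cite{Sho} proved it for $SL_n(k)$ when the characteristic is not too small. Each of these theorems yields an algorithm for the character table. Neither allows one to fix $k$ and let $n$ grow, and as far as we know the remaining cases have stayed open.

\medskip
Our answer is the following. Let $\kappa$ have order $d$, and let $n=md$. The irreducible representations $\Pi_\lambda$ of $GL_n(k)$ fixed by $\kappa$ correspond to the irreducible characters $\chi_{\lambda^{[d]}}$ of $GL_m(k)$, by raising Green's parameters to the $d$-th power. The conjugacy classes $g_{d\mu}$ on which a twisted character can be non-zero correspond to the classes $g_\mu$ of $GL_m(k)$, by dividing the sizes of the Jordan blocks by $d$. Theorem \ref{main} states that the suitably normalized twisted character $\Theta^\kappa_\lambda$ of $\Pi_\lambda$ satisfies
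\[
\Theta^\kappa_\lambda(g_{d\mu})=\cG_\kappa^{\,m}\;q^{(d-1)b(\mu)}\;\chi_{\lambda^{[d]}}(g_\mu).
\]
Here $\cG_\kappa$ is a product of $d-1$ Gauss sums, and $b(\mu)$ is an explicit integer. Consequently every entry of the character table of $SL_n(k)$ is an explicit combination of at most $\gcd(n,q-1)$ entries of Green's tables (Theorem \ref{table}).

\medskip
The method comes from Collacciani's proof \cite{Col} of Vogan's conjecture for $SL_n$. The parahoric restriction of a depth-zero representation of $GL_n(F)$, where $F$ is a $p$-adic field with residue field $k$, has a distinguished constituent, its \emph{head}. The head has multiplicity one and is extremal for an order which twisting preserves. It therefore inherits the self-twists of the $p$-adic representation, and this is used in \cite{Col} to match packets for $SL_n(F)$ and $SL_n(k)$. We apply the same principle to the intertwining operators and their traces. On the $p$-adic side these traces are described by the automorphic induction of Henniart and Herb \cite{HH}, which holds for every residue field. This is why no hypothesis on $q$ appears.

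Several other ingredients have precedents. We use Hopf algebras as in Zelevinsky \cite{Zel} and Macdonald \cite{Mac}. The passage from $\mu$ to $d\mu$ is familiar from the generalized Springer correspondence \cite{LS}. Silberger and Zink used parahoric restriction to compare $p$-adic and finite base change \cite{SiZ}. Evaluating transfer factors on companion matrices is an instance of an observation of Kottwitz \cite{Kot}. We do not compare our formula with the characteristic functions of character sheaves, and we do not treat unitary groups.

\medskip
Section \ref{secGL} recalls what we need about $GL_n$. Section \ref{secSL} reduces the problem to twisted characters. In Section \ref{secT} we define a transfer from twisted class functions on $GL_{md}(k)$ to class functions on $GL_m(k)$, and prove that it is an isomorphism of Hopf algebras. Section \ref{secP} contains the $p$-adic argument, which computes the transfer on a set of generators. The formula is deduced in Section \ref{secM}, which ends with two examples.

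\section*{Notation}
The following conventions hold throughout. All representations are complex.
\begin{itemize}
\item $k$ is a field with $q$ elements and characteristic $p$, and $k_r$ is its extension of degree $r$. We fix a non-trivial additive character $\psi$ of $k$. We put $G_n=GL_n(k)$ and $G'_n=SL_n(k)$, and $U_n$ is the group of upper unitriangular matrices. For a composition $\alpha$ of $n$, $P_\alpha=M_\alpha N_\alpha$ is the block upper triangular parabolic subgroup. Parabolic induction is denoted by $\times$.

\item $\kappa$ is a character of $k^\times$, viewed as a character of $G_n$ through the determinant. Its order is always denoted by $d$. We put
\[
\cG_\kappa=\kappa(-1)^{d(d-1)/2}\prod_{i=1}^{d-1}\ \sum_{a\in k^\times}\kappa(a)^i\psi(a).
\]
Thus $|\cG_\kappa|^2=q^{d-1}$, and $\cG_\kappa=q^{(d-1)/2}$ if $d$ is odd.

\item $Par$ is the set of partitions. The conjugate of a partition $\mu$ is $\mu^*$, and $b(\mu)=\sum_i\binom{\mu^*_i}{2}$. We write $d\mu$ for $(d\mu_1,d\mu_2,\dots)$. For two functions with values in $Par$, the relation $\mu\le\nu$ means that at each point the two partitions have the same size and are in dominance order.

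\item $\Phi$ is the set of monic irreducible polynomials $f\ne t$ in $k[t]$, and $q_f=q^{\deg f}$. For a monic polynomial $h$, the companion matrix $C(h)$ is the matrix of multiplication by $t$ modulo $h$ in the basis $1,t,t^2,\dots$. The conjugacy classes of $G_n$ are indexed by the functions $\mu:\Phi\to Par$ with $\sum_f\deg f\,|\mu(f)|=n$. The class $\mu$ is represented by the block diagonal matrix $g_\mu$ with blocks $C(f^{\mu(f)_i})$, taken in some order. We put $b(\mu)=\sum_f\deg f\; b(\mu(f))$.

\item $\Xi$ is the direct limit of the character groups of the $k_r^\times$ along the norm maps. It is isomorphic to the group of roots of unity of order prime to $p$, and the fixed points of $\xi\mapsto\xi^q$ are the characters of $k^\times$. An \emph{orbit} is an orbit of this map. $\Lambda_n$ is the set of functions $\lambda:\Xi\to Par$ which are constant on orbits and satisfy $\sum_\xi|\lambda(\xi)|=n$. We call $\lambda$ \emph{generic} if each $\lambda(\xi)$ has at most one part.

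\item $F$ is a finite extension of $\mathbb Q_p$ with residue field $k$ and ring of integers $\cO_F$. We put $K=GL_n(\cO_F)$, and $K^+$ is the kernel of $K\to G_n$. Local class field theory identifies $\Xi$ with the character group of the tame inertia group of $F$.
\end{itemize}

\section{Heads for $GL_n$}\label{secGL}
In this section we recall two situations in which a representation of $G_n$ has a distinguished constituent of multiplicity one.

\subsection{Green's parametrization}
The irreducible representations $\Pi_\lambda$ of $G_n$ are indexed by $\lambda\in\Lambda_n$. Let $\chi_\lambda$ be the character of $\Pi_\lambda$. We use the parametrization of \cite[Chapter IV]{Mac}, in which the partition $(n)$ corresponds to the Steinberg representation. It has the following properties \cite{Green,Mac,Zel}.
\begin{itemize}
\item[(G1)] The twist $\Pi_\lambda\otimes\kappa$ has parameter $\xi\mapsto\lambda(\kappa^{-1}\xi)$.
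\item[(G2)] Sending $\Pi_\lambda$ to the tensor product, over the orbits $\oo$, of the Schur functions $s_{\lambda(\oo)}$ turns parabolic induction and restriction into the product and coproduct of symmetric functions. In particular, both operations are compatible with the \emph{support} $\xi\mapsto|\lambda(\xi)|$.
\item[(G3)] The Gelfand--Graev representation of $G_n$ is the direct sum of the $\Pi_\lambda$ with $\lambda$ generic, each taken once.
\end{itemize}
For a composition $\alpha$ of $n$, let $\psi_\alpha(u)=\psi(\sum u_{i,i+1})$, where the sum runs over the $i$ such that $i$ and $i+1$ lie in the same block. Let $W_\alpha$ be the space of functions $v$ on $G_n$ with $v(ug)=\psi_\alpha(u)v(g)$ for $u\in U_n$. The group acts by right translation. Then $W_{(n)}$ is the Gelfand--Graev representation, and $W_\alpha=W_{(\alpha_1)}\times\dots\times W_{(\alpha_s)}$.

For $\lambda\in\Lambda_n$, let $\lambda_i$ be the generic parameter whose value at $\xi$ is the $i$-th part of $\lambda(\xi)$. The sizes of the non-empty $\lambda_1,\dots,\lambda_s$ form a partition $\alpha(\lambda)$ of $n$. We put
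\[
I_\lambda=\Pi_{\lambda_1}\times\dots\times\Pi_{\lambda_s}\subseteq W_{\alpha(\lambda)}.
\]

\begin{lemma}[cf.\ \cite{Zel}]\label{finitehead}
The representation $\Pi_\lambda$ has multiplicity $1$ in $I_\lambda$ and in $W_{\alpha(\lambda)}$. Every other constituent $\Pi_\omega$ of $I_\lambda$ satisfies $\omega>\lambda$.
\end{lemma}
\begin{proof}
By (G2), the multiplicity of $\Pi_\omega$ in a product of generic representations is a product of Kostka numbers. This gives the assertions about $I_\lambda$. By (G3), $W_{\alpha(\lambda)}$ is the sum of the products $\Pi_{\beta_1}\times\dots\times\Pi_{\beta_s}$, where $\beta_i$ is generic of the same size as $\lambda_i$. If such a product contains $\Pi_\lambda$, then $\sum_{i\le j}|\beta_i(\xi)|\le\sum_{i\le j}\lambda(\xi)_i$ for all $j$ and $\xi$. These inequalities become equalities when summed over $\xi$. Hence $\beta_i=\lambda_i$ for all $i$.
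\end{proof}

\subsection{The head of parahoric restriction}
Let $V$ be an irreducible representation of $GL_n(F)$ with tame Langlands parameter $(\rho,\mathsf N)$. Define $\lambda_V\in\Lambda_n$ by letting $\lambda_V(\xi)$ be the Jordan type of $\mathsf N$ on the $\xi$-eigenspace of inertia.

\begin{theorem}[{\cite[Proposition 6.2]{ScZ}, \cite[Appendix A]{SiZ}; see \cite[Section 1]{Col}}]\label{head}
Let $V$ be as above and tempered. Then $\Pi_{\lambda_V}$ has multiplicity $1$ in the representation $V^{K^+}$ of $G_n$, and every other constituent $\Pi_\omega$ satisfies $\omega>\lambda_V$.
\end{theorem}

The representation $\Pi_{\lambda_V}$ is the head of the parahoric restriction of $V$. Generic parameters are maximal, so $V^{K^+}$ coincides with its head when $\lambda_V$ is generic.

\section{Twisted characters and the representations of $SL_n(k)$}\label{secSL}
Here we express the characters of $G'_n$ in terms of twisted characters.

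\begin{defi}
A $\kappa$-operator on a representation $\Pi$ of $G_n$ is a linear map $A$ such that $A\Pi(x)=\kappa(x)\Pi(x)A$ for all $x\in G_n$. Its twisted character is the function $g\mapsto\tr(A\Pi(g))$. A $\kappa$-class function is a function $\varphi$ on $G_n$ such that $\varphi(xgx^{-1})=\kappa(x)\varphi(g)$ for all $x$ and $g$.
\end{defi}
Twisted characters are $\kappa$-class functions. We use the same terms for Levi subgroups and for $GL_n(F)$.

Let $S_\lambda$ be the group of those $\kappa$ with $\Pi_\lambda\otimes\kappa\cong\Pi_\lambda$. The map $\xi\mapsto\xi^d$ on $\Xi$ is surjective, and its kernel is generated by $\kappa$. By (G1), $\kappa$ lies in $S_\lambda$ if and only if $n=md$ and there is a parameter $\lambda^{[d]}\in\Lambda_m$, necessarily unique, with
\begin{equation}\label{flat}
\lambda(\xi)=\lambda^{[d]}(\xi^d)\qquad(\xi\in\Xi).
\end{equation}

Multiplication of functions by $\kappa^{-1}$ is a unitary $\kappa$-operator $A_\kappa$ on $W_\alpha$. We identify $\Pi_\lambda$ with its unique copy in $W_{\alpha(\lambda)}$. For $\kappa\in S_\lambda$ this copy is stable under $A_\kappa$, and we put
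\[
\Theta^\kappa_\lambda(g)=\tr\big(A_\kappa\Pi_\lambda(g)\big).
\]
In particular $\Theta^1_\lambda=\chi_\lambda$. For fixed $\kappa$, the Schur relations show that the $\Theta^\kappa_\lambda$ are orthonormal for the product $\langle\varphi,\varphi'\rangle=|G_n|^{-1}\sum_g\varphi(g)\overline{\varphi'(g)}$.

The twisted character of any $\kappa$-operator on a representation $\Pi$ is a linear combination of the $\Theta^\kappa_\omega$, where $\Pi_\omega$ is a constituent of $\Pi$ and $\kappa\in S_\omega$. Indeed, the operator moves the other isotypic components, so they do not contribute to the trace.

Let $H_\lambda\le k^\times$ be the common kernel of the elements of $S_\lambda$. For $a\in k^\times/H_\lambda$, let $\pi_{\lambda,a}$ be the space of functions in $\Pi_\lambda$ supported on $\det^{-1}(aH_\lambda)$.

\begin{prop}\label{clifford}
Let $\lambda$ run over representatives of the classes of $\Lambda_n$ under twisting, and let $a$ run over $k^\times/H_\lambda$. Then the $\pi_{\lambda,a}$ are the irreducible representations of $G'_n$, without repetition. The character of $\pi_{\lambda,a}$ is
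\[
\chi_{\lambda,a}=\frac1{|S_\lambda|}\sum_{\kappa\in S_\lambda}\kappa(a)\,\Theta^\kappa_\lambda|_{G'_n}.
\]
\end{prop}
\begin{proof}
The operator $|S_\lambda|^{-1}\sum_\kappa\kappa(a)A_\kappa$ projects $\Pi_\lambda$ onto $\pi_{\lambda,a}$. This gives the formula and the decomposition $\Pi_\lambda=\bigoplus_a\pi_{\lambda,a}$. The $|S_\lambda|$ summands are permuted transitively by $G_n$, so they are non-zero. By Frobenius reciprocity, $\dim\mathrm{Hom}_{G'_n}(\Pi_\lambda,\Pi_\omega)$ is the number of $\kappa$ with $\Pi_\omega\otimes\kappa\cong\Pi_\lambda$. Hence the summands are irreducible and pairwise inequivalent, and parameters in different classes have no summand in common. Every irreducible representation of $G'_n$ occurs in some $\Pi_\lambda$.
\end{proof}

\begin{rmk}
For fixed $\lambda$, the $\pi_{\lambda,a}$ form a fiber of the Macdonald--Vogan correspondence of \cite{Col}, and $S_\lambda$ is the component group attached to this fiber in \cite[Section 4]{Col}.
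\end{rmk}

\section{The transfer of twisted class functions}\label{secT}
The central statement of this section is Theorem \ref{hopf}, which shows that $\kappa$-class functions on $G_{md}$ multiply in the same way as class functions on $G_m$.

\subsection{Twisted classes}
\begin{lemma}\label{classes}
\begin{itemize}
\item[(a)] The character $\kappa$ is trivial on the centralizer $Z(g_\nu)$ if and only if $\nu=d\mu$ for some $\mu$. Hence $\kappa$-class functions vanish outside the classes of the $g_{d\mu}$, and take arbitrary values at the $g_{d\mu}$.
\item[(b)] A permutation matrix which permutes blocks of sizes divisible by $d$ lies in $\ker\kappa$.
\item[(c)] Let $f\in\Phi$ and $j=j_1+\dots+j_s$. Then $C(f^{dj})$ is conjugate under $\ker\kappa$ to a block upper triangular matrix with diagonal blocks $C(f^{dj_1}),\dots,C(f^{dj_s})$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $m_{f,j}$ be the multiplicity of $j$ in $\nu(f)$. The group $Z(g_\nu)$ is the semidirect product of a $p$-group and the groups $GL_{m_{f,j}}(k[t]/f)$. On the factor indexed by $(f,j)$, the determinant over $k$ is the $j$-th power of the norm of the determinant over $k[t]/f$. If $m_{f,j}>0$, its image is therefore $(k^\times)^j$.

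(b) Interchanging adjacent blocks of sizes $a$ and $a'$ has determinant $(-1)^{aa'}$, and $\kappa(-1)^d=1$.

(c) Take as $i$-th block of a basis of $k[t]/f^{dj}$ the polynomials $t^lf^{d(j_{i+1}+\dots+j_s)}$, for $0\le l<dj_i\deg f$. In this basis, multiplication by $t$ has the required form. These polynomials are monic of distinct degrees. So, once the order of the blocks is reversed, the transition matrix to the monomial basis is unitriangular. Now apply (b).
\end{proof}

By (b), the value of a $\kappa$-class function at $g_{d\mu}$ does not depend on the order of the blocks. Let $\cC^\kappa_m$ be the space of $\kappa$-class functions on $G_{md}$, and put $\cC^\kappa=\bigoplus_{m\ge0}\cC^\kappa_m$, an orthogonal sum.

\begin{defi}
The transfer $\cT:\cC^\kappa_m\to\cC^1_m$ is defined by
\[
\varphi(g_{d\mu})=\cG_\kappa^{\,m}\,q^{(d-1)b(\mu)}\,(\cT\varphi)(g_\mu).
\]
\end{defi}

By \cite[II (1.6)]{Mac}, the order of $Z(g_\nu)$ is $\prod_fq_f^{\sum_i(\nu(f)^*_i)^2}$ times a factor which depends only on the multiplicities of the parts. The conjugate of $d\mu(f)$ is obtained by repeating $d$ times each part of $\mu(f)^*$. Therefore
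\[
|Z(g_{d\mu})|=q^{(d-1)(m+2b(\mu))}\,|Z(g_\mu)|.
\]
Since $|\cG_\kappa|^2=q^{d-1}$, \emph{the transfer is a bijective isometry}.

\subsection{The Hopf algebra}
For $\kappa$-class functions $\varphi$ on $M_\alpha$, inflated to $P_\alpha$, and $\varphi'$ on $G_n$, put
\[
(i_\alpha\varphi)(g)=\frac1{|P_\alpha|}\sum_{\substack{x\in G_n\\ xgx^{-1}\in P_\alpha}}\kappa(x)^{-1}\varphi(xgx^{-1}),
\qquad
(r_\alpha\varphi')(l)=\frac1{|N_\alpha|}\sum_{u\in N_\alpha}\varphi'(lu).
\]
These maps are transitive and adjoint to each other. If $\varphi$ is the twisted character of $A$, then $i_\alpha\varphi$ is that of the operator $v\mapsto\kappa^{-1}\cdot(A\circ v)$ on the induced representation. If $\varphi'$ is the twisted character of $A$, then $r_\alpha\varphi'$ is that of $A$ on the $N_\alpha$-fixed vectors.

The $\kappa$-class functions on $M_\alpha$ are tensor products of $\kappa$-class functions on its factors, so they vanish unless $d$ divides every $\alpha_i$. Hence the compositions with two parts define a product on $\cC^\kappa$ and an adjoint coproduct $\Delta$.

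The Mackey formula for $r_\alpha i_\beta$ is proved as for $\kappa=1$ (see \cite{Zel}), by splitting the sum over $x$ into double cosets. The only change is that the term indexed by a block permutation matrix $w$ is multiplied by $\kappa(w)$. That term vanishes unless all the blocks have size divisible by $d$, and then $\kappa(w)=1$. So $\Delta$ is multiplicative, and $\cC^\kappa$ is a graded Hopf algebra. The algebra $\cC^1$ is commutative.

A \emph{divided power sequence} is a sequence of homogeneous elements $z_0=1,z_1,z_2,\dots$, with $\deg z_r=r\deg z_1$, such that $\Delta z_r=\sum_iz_i\otimes z_{r-i}$.

\begin{theorem}\label{hopf}
The transfer $\cT:\cC^\kappa\to\cC^1$ is an isometric isomorphism of Hopf algebras.
\end{theorem}
\begin{proof}
We view a matrix as a $k[t]$-module. For $f\in\Phi$, let $x^\kappa_{f,r}$ be the $\kappa$-class function supported on the class of $(k[t]/f^d)^r$, whose value at the matrix with $r$ blocks $C(f^d)$ is
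\[
\cG_\kappa^{\,r\deg f}\,q_f^{\,d\binom r2}.
\]
Then $\cT x^\kappa_{f,r}=x^1_{f,r}$.

\emph{Step 1: $(x^\kappa_{f,r})_r$ is a divided power sequence.} The value of $\Delta x^\kappa_{f,r}$ at $(g_{d\mu},g_{d\nu})$ is the average of $x^\kappa_{f,r}$ over the block upper triangular matrices with these diagonal blocks. It vanishes unless $f^d$ kills both blocks, that is, unless they are free modules over $k[t]/f^d$, of ranks $i$ and $r-i$ say. An extension of two such modules is killed by $f^d$ exactly when it splits. The split matrices are conjugate under the unipotent radical to the block diagonal one. Their proportion is the inverse of the order of $\mathrm{Ext}^1_{k[t]}$, that is, $q_f^{-di(r-i)}$. Since $\binom r2-i(r-i)=\binom i2+\binom{r-i}2$, the claim follows.

\emph{Step 2: triangularity.} For a class $\mu$ of $G_m$, let $x^\kappa_\mu$ be the product over $f$, in a fixed order, of the elements
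\[
\cdots x^\kappa_{f,\mu(f)^*_3}\,x^\kappa_{f,\mu(f)^*_2}\,x^\kappa_{f,\mu(f)^*_1}.
\]
Its value at $g_{d\nu}$ is a sum over flags of submodules. On the $f$-primary part $X$, the successive quotients of such a flag, starting from the top, are free over $k[t]/f^d$ of ranks $\mu(f)^*_1,\mu(f)^*_2,\dots$. The quotient of $X$ by the $j$-th step is killed by $f^{dj}$, so it is a quotient of $X/f^{dj}X$. Comparing lengths gives $\sum_{i\le j}\mu(f)^*_i\le\sum_{i\le j}\nu(f)^*_i$. Hence the value is zero unless $\nu\le\mu$.

If $\nu=\mu$, the only flag is $X\supset f^dX\supset f^{2d}X\supset\cdots$. By Lemma \ref{classes}(b) and (c), an element of $\ker\kappa$ conjugates $g_{d\mu}$ to a matrix adapted to this flag with all diagonal blocks of the form $C(f^d)$. Hence $x^\kappa_\mu(g_{d\mu})=\cG_\kappa^m\,q^{db(\mu)}$. If $\delta_\mu$ denotes the characteristic function of the class of $g_\mu$, we obtain
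\begin{equation}\label{triang}
\cT x^\kappa_\mu\in q^{b(\mu)}\delta_\mu+\sum_{\nu<\mu}\mathbb C\,\delta_\nu .
\end{equation}
This also holds for $x^1_\mu$, by the case $\kappa=1$. In particular the $x^\kappa_\mu$ form a basis of $\cC^\kappa$, and the $x^1_\mu$ form a basis of $\cC^1$.

\emph{Step 3: conclusion.} For a word $w$ in the letters $(f,r)$, $r\ge1$, let $w^\kappa$ be the corresponding product of the $x^\kappa_{f,r}$. We claim that $\langle w^\kappa,v^\kappa\rangle=\langle w^1,v^1\rangle$ for all words $w,v$. For single letters this holds because $\cT$ is an isometry. Otherwise we may assume $w=w_1w_2$ with $w_1,w_2$ non-empty, and then
\[
\langle w^\kappa,v^\kappa\rangle=\langle w_1^\kappa\otimes w_2^\kappa,\Delta v^\kappa\rangle .
\]
By Step 1, $\Delta v^\kappa$ is a sum of tensor products of words, given by a formula independent of $\kappa$. The claim follows by induction on the degree.

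Thus $w^\kappa\mapsto w^1$ extends to a bijective isometry $\mathcal S:\cC^\kappa\to\cC^1$. It is multiplicative, and hence comultiplicative by adjunction. The operator $\cT\mathcal S^{-1}$ on $\cC^1_m$ is unitary, and it is unipotent by \eqref{triang}. So it is the identity.
\end{proof}

\subsection{Primitive elements}
In positive degree, the primitive elements of $\cC^1$ form the orthogonal complement of the products of elements of positive degree. Let $\pr$ be the orthogonal projection onto them. If $(z_r)$ is a divided power sequence in $\cC^1$, the coefficients of $\log\sum z_rY^r$ are primitive, and they differ from the $z_r$ by sums of products. Therefore
\begin{equation}\label{log}
\sum_{r\ge1}\pr(z_r)\,Y^r=\log\sum_{r\ge0}z_r\,Y^r .
\end{equation}

\begin{lemma}\label{prim}
Let $\varphi\in\cC^1_m$, with $m\geq 1$.
\begin{itemize}
\item[(a)] If $f\in\Phi$ and $m=j\deg f$, then
\[
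(\pr\varphi)(C(f^j))=\sum_{(j_1,\dots,j_s)}\frac{(-1)^{s-1}}{s}\,(r_\alpha\varphi)\big(C(f^{j_1}),\dots,C(f^{j_s})\big).
\]
The sum runs over the compositions of $j$, and $\alpha_i=j_i\deg f$.
\item[(b)] If $\varphi$ is primitive and vanishes at all the matrices $C(f^j)$, then $\varphi=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Define $y_{f,j}\in\cC^1$ by $\langle\varphi,y_{f,j}\rangle=\varphi(C(f^j))$. The module $k[t]/f^j$ has exactly one submodule of each length. Hence evaluation at the matrices $C(f^j)$, extended by zero in the degrees not divisible by $\deg f$, is an algebra homomorphism. Equivalently, $(y_{f,j})_j$ is a divided power sequence. Since $(\pr\varphi)(C(f^j))=\langle\varphi,\pr y_{f,j}\rangle$, part (a) follows from \eqref{log} and adjunction.

The $x^1_{f,j}$ generate $\cC^1$, so the $\pr x^1_{f,j}$ with $j\deg f=m$ span the primitive elements of degree $m$. They have disjoint supports. The homomorphism above sends $x^1_{f,1}$ to $1$, and $x^1_{f,r}$ to $0$ for $r\ge2$. By \eqref{log}, the value of $\pr x^1_{f,j}$ at $C(f^j)$ is $(-1)^{j-1}/j\ne0$. This proves (b).
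\end{proof}

\subsection{Generic representations}
Let $\Gamma^\kappa_m\in\cC^\kappa_m$ be the twisted character of $A_\kappa$ on $W_{(md)}$. By (G3),
\begin{equation}\label{GG}
\Gamma^\kappa_m=\sum_{\lambda\text{ generic},\ \kappa\in S_\lambda}\Theta^\kappa_\lambda .
\end{equation}
For an orbit $\oo$ and $r\ge0$, let $E^\kappa_{\oo,r}=\Theta^\kappa_\lambda$, where $\lambda^{[d]}$ equals $(r)$ on $\oo$ and is empty elsewhere. This element has degree $r|\oo|$.

\begin{lemma}\label{generic}
The sequences $(\Gamma^\kappa_m)_m$ and $(E^\kappa_{\oo,r})_r$ are divided power sequences. Moreover $\cT\Gamma^\kappa_m=\Gamma^1_m$.
\end{lemma}
\begin{proof}
Let $\alpha=(n_1,n_2)$, with $n_1$ and $n_2$ divisible by $d$, and let $w=\left(\begin{smallmatrix}0&1_{n_2}\\1_{n_1}&0\end{smallmatrix}\right)$. The $N_\alpha$-fixed functions in $W_{(n)}$ are supported on $U_nwP_\alpha$. Sending $v$ to the function $l\mapsto v(wl)$ identifies them with $W_{(n_1)}\otimes W_{(n_2)}$. This is the usual heredity of Whittaker models. Since $\kappa(w)=1$, the identification commutes with $A_\kappa$. So $(\Gamma^\kappa_m)$ is a divided power sequence.

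Now insert \eqref{GG} in the identity $\Delta\Gamma^\kappa_m=\sum\Gamma^\kappa_i\otimes\Gamma^\kappa_{m-i}$, and keep the terms whose total support is that of $E^\kappa_{\oo,r}$. A generic parameter is determined by its support, so we obtain $\Delta E^\kappa_{\oo,r}=\sum E^\kappa_{\oo,i}\otimes E^\kappa_{\oo,r-i}$.

Let $n=md$. We have
\[
\Gamma^\kappa_m(g)=\sum_{x\in U_n\backslash G_n,\ xgx^{-1}\in U_n}\kappa(x)^{-1}\psi_{(n)}(xgx^{-1}),
\]
so $\Gamma^\kappa_m$ is supported on unipotent elements. If $u\in U_n$ is the standard Jordan block, only diagonal matrices $x$ contribute. Taking $a_i=x_i/x_{i+1}$ and $x_n$ as variables, we find
\[
\Gamma^\kappa_m(u)=(q-1)\prod_{i=1}^{n-1}\sum_{a\in k^\times}\kappa(a)^{-i}\psi(a)
=(q-1)(-1)^{m-1}\Big(\prod_{i=1}^{d-1}\sum_{a\in k^\times}\kappa(a)^{i}\psi(a)\Big)^m .
\]
The matrix $C((t-1)^n)$ is conjugate to $u$ by an element of determinant $(-1)^{n(n-1)/2}$. Also $\kappa(-1)^{n(n-1)/2}=\kappa(-1)^{md(d-1)/2}$: if $d$ is odd then $\kappa(-1)=1$, and if $d$ is even the exponents have the same parity. Therefore $\cT\Gamma^\kappa_m$ and $\Gamma^1_m$ both take the value $(q-1)(-1)^{m-1}$ at $C((t-1)^m)$.

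By induction on $m$ and Theorem \ref{hopf}, the difference $\cT\Gamma^\kappa_m-\Gamma^1_m$ is primitive. It vanishes at every $C(f^j)$, so it is zero by Lemma \ref{prim}(b).
\end{proof}

By adjunction, pairing with $\sum_m\Gamma^\kappa_m$ is an algebra homomorphism
\[
\mathrm{wh}^\kappa:\cC^\kappa\to\mathbb C .
\]
It takes the value $1$ at $\Theta^\kappa_\lambda$ for generic $\lambda$, and $\mathrm{wh}^1\circ\cT=\mathrm{wh}^\kappa$.

\section{Reduction of automorphic induction}\label{secP}
This section leads to Proposition \ref{key}, which computes the transfer of the $E^\kappa_{\oo,r}$.

Let $\tk$ be the character of $F^\times$ which lifts $\kappa$ on $\cO_F^\times$ and is trivial on a chosen uniformizer. Its kernel is the norm group of a cyclic extension $E/F$ of degree $d$, which is totally and tamely ramified. In particular $E$ has residue field $k$. Let $\sigma$ generate $\mathrm{Gal}(E/F)$, and let $n=md$.

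\subsection{Twisted characters at companion matrices}
Let $A$ be a non-zero $\tk$-operator on an irreducible representation $V$ of $GL_n(F)$. On the regular semisimple set, the distribution $\phi\mapsto\tr(AV(\phi))$ is given by a locally constant function $\Theta_{V,A}$ \cite[Section 3]{HH}. Since $\tk$ is tame, $A$ commutes with $K^+$ and restricts to a $\kappa$-operator on $V^{K^+}$. Let $\overline\Theta_{V,A}\in\cC^\kappa_m$ be the twisted character of this restriction.

\begin{lemma}\label{SS}
Assume $V^{K^+}\ne0$. Let $h\in\cO_F[t]$ be monic of degree $n$, with reduction $f^{dj}$ for some $f\in\Phi$. Assume that $\cO_F[t]/h$ is the ring of integers of a field $L$ containing $E$. Then
\[
\Theta_{V,A}(C(h))=dj\;\cG_\kappa^{\,m}\;\big(\pr\cT\,\overline\Theta_{V,A}\big)(C(f^j)).
\]
\end{lemma}
\begin{proof}
Put $\gamma=C(h)$, and identify $\cO_F^n$ with $\cO_L$. The ramification index of $L/F$ is $e=dj$. The lattices stable under $\gamma$ are the fractional ideals $\mathfrak p_L^i$. Elements of $K$ preserve the types of the vertices of the building of $PGL_n(F)$. So the simplices stable under $\gamma$ are fixed pointwise, and they correspond to the non-empty subsets $S$ of $\mathbb Z/e\mathbb Z$. Let $K_S^+$ be the pro-unipotent radical of the parahoric subgroup of a simplex $S$. The operator $A$ commutes with all these groups. Let $\theta(S)$ be the trace of $AV(\gamma)$ on $V^{K_S^+}$. We first prove that
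\begin{equation}\label{lefschetz}
\Theta_{V,A}(\gamma)=\sum_{S}(-1)^{|S|-1}\theta(S),
\end{equation}
a twisted form of the character formula of Schneider and Stuhler \cite[III.4]{SS}.

Choose an open normal subgroup $K_0$ of $K$, contained in the $K_S^+$ for these finitely many $S$. Take it so small that $\Theta_{V,A}$ is constant on $\gamma K_0$, and that all elements of $\gamma K_0$ have the same fixed points in the building. This is possible because fixed point sets are convex and that of $\gamma$ is bounded. Let $\Sigma$ be a finite convex $K$-stable subcomplex containing these fixed points, and let $V_\Sigma$ be the sum of the $V^{K^+_x}$ over the vertices $x$ of $\Sigma$. Since $V$ is generated by $V^{K^+}$ and is admissible, we can take $\Sigma$ so large that $V^{K_0}\subseteq V_\Sigma$.

By \cite[Theorem 2.4]{MS}, the chain complex of $\Sigma$ with coefficients $S\mapsto V^{K_S^+}$ is a resolution of $V_\Sigma$. Both $K$ and $A$ act on it. So for every $\gamma'\in\gamma K_0$, the trace of $AV(\gamma')$ on $V_\Sigma$ is the right hand side of \eqref{lefschetz}. The average of these traces is the trace of $AV(\gamma)$ on $V^{K_0}$, which is $\Theta_{V,A}(\gamma)$. This proves \eqref{lefschetz}.

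Multiplication by a uniformizer of $L$ commutes with $\gamma$. It also commutes with $A$, because its determinant is a norm from $E$. Hence $\theta(S+1)=\theta(S)$, and \eqref{lefschetz} becomes
\[
\Theta_{V,A}(\gamma)=e\sum_{S\ni0}\frac{(-1)^{|S|-1}}{|S|}\,\theta(S).
\]
A subset $S\ni0$ with $s$ elements is a flag of submodules of $k[t]/f^{e}$, with successive quotients $k[t]/f^{e_1},\dots,k[t]/f^{e_s}$. Every composition $(e_1,\dots,e_s)$ of $e$ arises once. The space $V^{K_S^+}$ consists of the vectors of $V^{K^+}$ fixed by the unipotent radical of the stabilizer of this flag. Put $\alpha_i=e_i\deg f$. By Lemma \ref{classes}(a), applied to $r_\alpha\overline\Theta_{V,A}$, we have $\theta(S)=0$ unless $e_i=dj_i$ for all $i$. In that case Lemma \ref{classes}(c) and Theorem \ref{hopf} give
\begin{align*}
\theta(S)&=\big(r_\alpha\overline\Theta_{V,A}\big)\big(C(f^{dj_1}),\dots,C(f^{dj_s})\big)\\
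&=\cG_\kappa^{\,m}\,\big(r_{\alpha/d}\,\cT\overline\Theta_{V,A}\big)\big(C(f^{j_1}),\dots,C(f^{j_s})\big),
\end{align*}
because $b$ vanishes on cyclic modules. We conclude by Lemma \ref{prim}(a).
\end{proof}

\subsection{The identity of Henniart and Herb}
Fix a basis $\varepsilon_1,\dots,\varepsilon_d$ of $\cO_E$ over $\cO_F$. It defines an embedding $GL_m(E)\subseteq GL_n(F)$. Put $D=\det(\sigma^i\varepsilon_l)$. For $\gamma\in GL_m(E)$ with characteristic polynomial $h_E\in E[t]$, put
\[
R(\gamma)=D^{-m}\prod_{0\le i<i'<d}\mathrm{Res}(\sigma^ih_E,\sigma^{i'}h_E),
\]
where $\mathrm{Res}$ is the resultant. This element is fixed by $\sigma$, so it lies in $F$.

\begin{theorem}[{\cite[Theorem 1.3 and 3.11]{HH}, \cite{Hen}}]\label{AI}
Let $\tau$ be an irreducible tempered representation of $GL_m(E)$, with character $\Theta_\tau$. Let $V$ be the irreducible representation of $GL_n(F)$ whose Langlands parameter is induced from that of $\tau$. Then $V$ is tempered and has a non-zero $\tk$-operator $A$. There is a constant $c$ such that
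\[
\Theta_{V,A}(\gamma)=c\;\tk(R(\gamma))\;|R(\gamma)|_F^{-1}\sum_{i=0}^{d-1}\Theta_\tau(\sigma^i\gamma)
\]
for all $\gamma\in GL_m(E)$ whose determinant is a unit and whose characteristic polynomial over $F$ is irreducible.
\end{theorem}

\begin{rmk}
The character identity is proved in \cite{HH}, and its compatibility with Langlands parameters in \cite{Hen}. The element $R(\gamma)^2$ is a constant times a norm from $E$. So replacing $\tk(R(\gamma))$ by its inverse only changes $c$, and the statement does not depend on whether intertwining operators are defined with $\tk$ or with $\tk^{-1}$.
\end{rmk}

\begin{prop}\label{key}
For every orbit $\oo$ and every $r\ge0$, we have $\cT E^\kappa_{\oo,r}=E^1_{\oo,r}$.
\end{prop}
\begin{proof}
Let $r\ge1$ and $m=r|\oo|$. Choose an irreducible tame representation of $W_E$ with finite image, on which inertia acts by the characters in $\oo$. Let $\tau$ be the square integrable representation of $GL_m(E)$ whose parameter is its tensor product with the special representation of dimension $r$. Let $V$ and $A$ be as in Theorem \ref{AI}.

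\emph{Step 1: the heads.} The parameter $\lambda_\tau$ equals $(r)$ on $\oo$ and is empty elsewhere. The norm from $Ek_l$ to $Fk_l$, the unramified extensions of degree $l$, induces the $d$-th power map on $k_l^\times$. So restriction from the inertia group of $F$ to that of $E$ is the map $\xi\mapsto\xi^d$ on $\Xi$. As $E/F$ is totally ramified, it follows that $\lambda_V(\xi)=\lambda_\tau(\xi^d)$, which is \eqref{flat}.

Both parameters are generic. By Theorem \ref{head}, the parahoric restrictions of $\tau$ and $V$ are irreducible and equal to their heads. Thus that of $\tau$ has character $E^1_{\oo,r}$. The operator $A$ is invertible, so by Schur's lemma it restricts to a non-zero multiple of $A_\kappa$ on the head of $V$. After rescaling $A$ we have $\overline\Theta_{V,A}=E^\kappa_{\oo,r}$.

\emph{Step 2: test elements.} Let $f\in\Phi$ and $m=j\deg f$. Choose an extension $L/E$ with residue degree $\deg f$ and ramification index $j$. Let $\gamma\in L$ be the sum of a uniformizer and the Teichm\"uller lift of a root of $f$. The ring $\cO_F[\gamma]$ contains a uniformizer and surjects onto the residue field, so $\cO_L=\cO_F[\gamma]=\cO_E[\gamma]$. Let $h_E$ and $h=\prod_i\sigma^ih_E$ be the minimal polynomials of $\gamma$ over $E$ and over $F$. Their reductions are $f^j$ and $f^{dj}$.

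The $E$-basis $1,\gamma,\dots,\gamma^{m-1}$ of $L$ identifies $\gamma$ with $C(h_E)\in GL_m(E)$. In $GL_n(F)$ we have $\gamma=xC(h)x^{-1}$, where $x$ expresses the basis $1,\gamma,\dots,\gamma^{n-1}$ in terms of the basis $(\varepsilon_l\gamma^i)$. Both are bases of $\cO_L$, so $\det x$ is a unit.

To compute $\det x$, apply the $n$ embeddings of $L$ over $F$ to both bases. The first basis gives the Vandermonde determinant of the roots of $h$. The second gives $\pm D^m$ times the product of the Vandermonde determinants of the roots of the $\sigma^ih_E$. Hence $\det x=\pm R(\gamma)$, with a sign which depends only on $m$ and $d$. Since $\Theta_{V,A}(\gamma)=\tk(\det x)\,\Theta_{V,A}(C(h))$, Theorem \ref{AI} becomes
\begin{equation}\label{companion}
\Theta_{V,A}(C(h))=c'\sum_{i=0}^{d-1}\Theta_\tau\big(C(\sigma^ih_E)\big),
\end{equation}
where $c'$ does not depend on $f$ or $j$.

\emph{Step 3: reduction.} Apply Lemma \ref{SS} to the left hand side of \eqref{companion}. Apply it also to each term on the right, over the base field $E$ and with trivial twisting character. Every $\sigma^ih_E$ has reduction $f^j$, so we get
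\[
dj\;\cG_\kappa^{\,m}\,\big(\pr\cT E^\kappa_{\oo,r}\big)(C(f^j))=c'\,dj\,\big(\pr E^1_{\oo,r}\big)(C(f^j)).
\]
This holds for all $f$ and $j$ with $j\deg f=m$. By Lemma \ref{prim}(b), there is a constant $c_r$ with
\[
\pr\cT E^\kappa_{\oo,r}=c_r\,\pr E^1_{\oo,r}.
\]

\emph{Step 4: the constant.} By Lemma \ref{generic} and Theorem \ref{hopf}, both $(\cT E^\kappa_{\oo,r})_r$ and $(E^1_{\oo,r})_r$ are divided power sequences. The homomorphism $\mathrm{wh}^1$ sends all their terms to $1$. By \eqref{log}, it sends both $\pr\cT E^\kappa_{\oo,r}$ and $\pr E^1_{\oo,r}$ to the coefficient of $Y^r$ in $-\log(1-Y)$, which is $1/r$. Hence $c_r=1$ for all $r$. The two generating series then have the same logarithm, so they are equal.
\end{proof}

\section{The character table}\label{secM}
We can now compute all the twisted characters (Theorem \ref{main}), and with them the characters of $G'_n$ (Theorem \ref{table}).

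\subsection{The formula}
\begin{theorem}\label{main}
Let $\lambda\in\Lambda_n$, let $\kappa\in S_\lambda$ have order $d$, and put $m=n/d$. For every conjugacy class $\mu$ of $G_m$,
\[
\Theta^\kappa_\lambda(g_{d\mu})=\cG_\kappa^{\,m}\;q^{(d-1)b(\mu)}\;\chi_{\lambda^{[d]}}(g_\mu).
\]
The function $\Theta^\kappa_\lambda$ vanishes on all other classes.
\end{theorem}
\begin{proof}
The last assertion is Lemma \ref{classes}(a). We must show that $\cT\Theta^\kappa_\lambda=\chi_{\lambda^{[d]}}$.

Suppose first that $\lambda$ is generic, and write $\lambda^{[d]}(\oo)=(r_\oo)$. The representations underlying the $E^\kappa_{\oo,r_\oo}$ have disjoint supports. By (G2) their product is $\Pi_\lambda$, so $\prod_\oo E^\kappa_{\oo,r_\oo}$ is a multiple of $\Theta^\kappa_\lambda$. Applying $\mathrm{wh}^\kappa$ shows that the two are equal. Theorem \ref{hopf} and Proposition \ref{key} now give
\[
\cT\Theta^\kappa_\lambda=\prod_\oo E^1_{\oo,r_\oo}=\chi_{\lambda^{[d]}}.
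\]

In general we argue by descending induction on $\lambda$. The generic parameters $\lambda_i$ are fixed by $\kappa$, and $(\lambda_i)^{[d]}=(\lambda^{[d]})_i$. The operator $A_\kappa$ on $W_{\alpha(\lambda)}$ is induced from the operators $A_\kappa$ on the Gelfand--Graev representations of the blocks. It therefore preserves $I_\lambda$, and its twisted character there is $\prod_i\Theta^\kappa_{\lambda_i}$. By Lemma \ref{finitehead} and the definition of $\Theta^\kappa_\lambda$,
\[
\prod_i\Theta^\kappa_{\lambda_i}\in\Theta^\kappa_\lambda+\sum_{\omega>\lambda,\ \kappa\in S_\omega}\mathbb C\,\Theta^\kappa_\omega .
\]
By the generic case, the transfer of the left hand side is the character of $I_{\lambda^{[d]}}$. Apply Lemma \ref{finitehead} to this representation, and use the induction hypothesis. We find that $\cT\Theta^\kappa_\lambda-\chi_{\lambda^{[d]}}$ is a linear combination of the functions $\cT\Theta^\kappa_\omega=\chi_{\omega^{[d]}}$, for $\omega>\lambda$ with $\kappa\in S_\omega$. Since $\cT$ is an isometry, both $\cT\Theta^\kappa_\lambda$ and $\chi_{\lambda^{[d]}}$ are orthogonal to all these functions. So their difference is zero.
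\end{proof}

\begin{theorem}\label{table}
Let $k$ be any finite field and $n\ge1$. Write $g\in SL_n(k)$ as $g=xg_\nu x^{-1}$, with $x\in GL_n(k)$. For $\lambda\in\Lambda_n$ and $a\in k^\times/H_\lambda$, the irreducible character $\chi_{\lambda,a}$ of $SL_n(k)$ takes at $g$ the value
\[
\chi_{\lambda,a}(g)=\frac1{|S_\lambda|}\sum_{\kappa}\kappa(a\det x)\;\cG_\kappa^{\,n/d}\;q^{(d-1)b(\nu/d)}\;\chi_{\lambda^{[d]}}(g_{\nu/d}).
\]
The sum runs over those $\kappa\in S_\lambda$ whose order $d$ divides every part of every $\nu(f)$. Every irreducible character of $SL_n(k)$ is of this form.
\end{theorem}
\begin{proof}
Combine Proposition \ref{clifford} with Theorem \ref{main} and the relation $\Theta^\kappa_\lambda(g)=\kappa(x)\Theta^\kappa_\lambda(g_\nu)$.
\end{proof}

\begin{rmk}
The character table of $PSL_n(k)$ consists of the rows which are trivial on the center. The proof of Proposition \ref{clifford} also applies to any group between $SL_n(k)$ and $GL_n(k)$. One replaces $S_\lambda$ by the subgroup of its elements which are trivial on that group, and the same formula results.
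\end{rmk}

\subsection{Examples}
We work out one classical case and one family over a small field.
\begin{enumerate}
\item \textbf{The group $SL_3(k)$.} Let $q\equiv1\pmod 3$, and let $S_\lambda$ be generated by a character $\kappa$ of order $3$. Then $\Pi_\lambda$ is cuspidal or an irreducible principal series representation, and in both cases $\chi_\lambda$ equals $1$ on regular unipotent elements. Here $m=1$ and $\cG_\kappa=q$. For $g=xC((t-1)^3)x^{-1}$ we obtain
\[
\chi_{\lambda,a}(g)=\frac{1+q\,\kappa(a\det x)+q\,\kappa(a\det x)^{-1}}3\in\Big\{\frac{1+2q}3,\ \frac{1-q}3\Big\},
\]
in agreement with \cite{SF}.

\item \textbf{The groups $SL_{2m}(\mathbb F_3)$.} Let $q=3$ and let $\kappa$ be the quadratic character, so that $\cG_\kappa^2=-3$. Let $\Pi_\lambda$ be induced from the character $1\otimes\kappa$ of $G_m\times G_m$. Then $\chi_{\lambda^{[2]}}$ is the trivial character of $G_m$. For every $m$, and every $\mu$ with $g_{2\mu}\in SL_{2m}(\mathbb F_3)$, the two constituents of $\Pi_\lambda$ satisfy
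\[
\chi_{\lambda,1}(g_{2\mu})-\chi_{\lambda,-1}(g_{2\mu})=\cG_\kappa^{\,m}\,3^{b(\mu)}.
\]
For $m=2$ they have degree $65$. The unipotent elements of Jordan types $(2,2)$ and $(4)$ stabilize $13$ planes and $1$ plane respectively, and these are the values of $\chi_\lambda$. Hence $\chi_{\lambda,1}$ takes the values $2$ and $-1$ at the representatives $g_{(2,2)}$ and $g_{(4)}$, and $\chi_{\lambda,-1}$ takes the values $11$ and $2$.
\end{enumerate}

\end{document}
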